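\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}

\title[Vertex isoperimetry in the permutahedron]{Vertex isoperimetry in the permutahedron and random Mallows permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the vertex-isoperimetric problem in the permutahedron asymptotically. Among sets of permutations of $n$ letters with a given size between $C^n$ and $n!-C^n$, balls have the smallest boundary, up to a factor which tends to $1$ as $C\to\infty$. The optimal boundary is given by the Gaussian profile for large sets, and by the entropy of the limit shape of Mallows permutations for exponentially small ones.
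\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The vertex-isoperimetric problem asks for the smallest boundary of a set of given size in a graph. It is a basic question of extremal combinatorics, and it underlies concentration of measure and lower bounds for separators and bandwidth. Harper \cite{Har} solved it for the cube, where balls are optimal. Bollob\'as and Leader \cite{BL} solved it for grids, and Alon, Boppana and Spencer \cite{ABS} found the asymptotics of large neighborhoods in powers of a fixed graph. All these graphs are Cartesian products, and the proofs depend on that.

For permutations, the counterpart of the cube is the \emph{permutahedron}. This is the graph on $\Sym_n$ whose edges exchange two adjacent letters, so that its metric is the Kendall distance. It is not a product. The study of its isoperimetry was initiated by Collares, Doolittle and Erde \cite{CDE}, who obtained nearly sharp bounds for the edge boundary of small sets. For a set $A$ containing half of the permutations, the spectral gap \cite{Bac} gives an edge boundary of order at least $n^{-2}|A|$, cf.\ \cite[Lemma 3.1]{CDE}, and hence a vertex boundary of order at least $n^{-3}|A|$. A ball has vertex boundary of order $n^{-3/2}|A|$. Martingale methods \cite{Mau} give concentration, but do not control the boundary itself. We know of no earlier determination of even the order of magnitude of the optimal vertex boundary. (The graph generated by all transpositions leads to a different problem, see \cite{EFF}.)

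In this paper we prove an asymptotic version of Harper's theorem for the permutahedron, with the sharp constant. For every $\eps>0$ there is a $C$ such that no set of size between $C^n$ and $n!-C^n$ has a boundary smaller than $1-\eps$ times that of a ball of the same size, see Theorem \ref{Theorem_main}. In particular, the smallest boundary of a set of density $1/2$, and the bandwidth of the permutahedron, are both
$$
 \left(\frac{6}{\sqrt{2\pi}}+o(1)\right)\frac{n!}{n^{3/2}}.
$$
We also find the optimal growth of neighborhoods, and prove a concentration inequality for Lipschitz functions which is exact for every $n$.

The main idea comes from the work of Gorin and Kenyon \cite{GK} on the six-vertex model with rare corners, which builds on Starr's limit shape \cite{Sta} for Mallows permutations \cite{Mal}. They show that the limit shapes of restricted Mallows permutations satisfy the Liouville equation, whose solutions they express through Moebius transformations of $e^{rx}$ and $e^{ry}$. We turn this equation into a comparison principle. For a uniform element of a set with small boundary, its integrated form survives as an \emph{inequality}, in which the relative size of the boundary plays the role of $r/n$. Comparison with the Moebius solutions then shows that the set has at least as much entropy as the Mallows measure.

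Three other ingredients are adapted from elsewhere. The induction with the Gaussian profile in Section \ref{Section_large} is in the spirit of Bobkov \cite{Bob}. Passing to a subset with the smallest expansion ratio is a device familiar from Cheeger sets and from Petridis \cite{Pet}. The averaging over windows in Lemma \ref{Lemma_subsolution} is a version of the one-block estimate of Guo, Papanicolaou and Varadhan \cite{GPV}.

Our theorem is asymptotic, and the exact statement is false for $n=4$, see Example \ref{Example_four}. We do not know whether it holds for larger $n$. We also do not obtain sharp bounds when a set or its complement has fewer than $C^n$ elements, and we do not treat the edge boundary.

\section{Problem setup}

\subsection{The permutahedron and its balls}

We regard $\sigma\in\Sym_n$ as the word $\sigma(1)\dots\sigma(n)$. Its neighbors are the words $\sigma s_x$, $1\le x<n$, obtained by exchanging the letters in positions $x$ and $x+1$. The distance from $\sigma$ to the identity is the number of inversions $\inv(\sigma)$. We set
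$$
 N=\binom n2,\qquad B_k=\{\sigma\mid \inv(\sigma)\le k\},\qquad I_k=\#\{\sigma\mid \inv(\sigma)=k\}.
$$

\begin{definition}
The \emph{boundary} of $A\subset\Sym_n$ is $\partial A=\{\sigma\in A\mid \sigma s_x\notin A\text{ for some }x\}$.
\end{definition}

Thus $|\partial B_k|=I_k$ for $k<N$. The outer boundary of a set is the boundary of its complement, and the complement of a ball is a ball. Hence the problems for inner and outer boundaries are equivalent.

\begin{question}\label{Question_main}
How small can $|\partial A|$ be for a given $|A|$? Are balls optimal?
\end{question}

\begin{example}\label{Example_four}
For $n=4$, let $A$ be the complement of the square $\{1234,2134,1243,2143\}$. Then $|A|=20=|B_4|$, while $|\partial A|=4<5=|\partial B_4|$.
\end{example}

We write $\Phi$ for the standard normal distribution function, and $\U=\Phi'\circ\Phi^{-1}$ for the Gaussian isoperimetric profile. The function $\U$ is concave on $[0,1]$ and symmetric about $1/2$. It satisfies $\U(0)=0$, $\U''=-1/\U$, and $\U(\alpha)\sim\alpha\sqrt{2\ln(1/\alpha)}$ as $\alpha\to0$.

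\begin{lemma}\label{Lemma_Mahonian}
We have $I_k=I_{N-k}$, and the sequences $I_k$ and $|B_k|$ are log-concave. Moreover, as $n\to\infty$:
\begin{enumerate}
\item If $k/n\to\infty$ and $(N-k)/n\to\infty$, then $I_{k+1}/I_k\to1$ and $I_k/|B_k|\to0$.
\item If $6n^{-3/2}(k-N/2)\to x$, then $|B_k|/n!\to\Phi(x)$ and $I_k/n!\sim 6n^{-3/2}\Phi'(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertions follow from the classical formula
\begin{equation}\label{eq_product}
 \sum_k I_kq^k=\prod_{m=1}^n(1+q+\dots+q^{m-1}),
\end{equation}
because convolution preserves log-concavity. The formula also gives
\begin{equation}\label{eq_ball_bound}
 |B_k|\le\binom{n+k}{n}\le\bigl(e(1+k/n)\bigr)^n.
\end{equation}
By log-concavity, both $I_{k+1}/I_k$ and $|B_k|/|B_{k-1}|$ are at most $|B_k|^{1/k}$, which tends to $1$ when $k/n\to\infty$. Together with the symmetry, this proves (1).

By \eqref{eq_product}, the number of inversions of a uniform permutation is a sum of independent uniform variables. Its variance is $n(n-1)(2n+5)/72\sim n^3/36$. The central limit theorem applies, and for log-concave sequences it implies the local limit theorem \cite{Ben}. This proves (2).
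\end{proof}

\subsection{Mallows permutations and the Liouville equation}

The Mallows measure gives $\sigma$ the probability $q^{\inv(\sigma)}/Z$. For $q=e^{-r/n}$, the points $(x/n,\sigma(x)/n)$ have a limiting density $g$ on $[0,1]^2$ with uniform marginals \cite{Sta}. It maximizes the variational problem of \cite{GK}, whose Euler--Lagrange equation is the Liouville equation $(\ln g)_{xy}=2rg$.

Let $f(x)=\int_0^y g(x,t)\,\dd t$, which is, up to normalization, a derivative of the six-vertex height function. One integration in $y$ gives $g_x=r(2f-1)g$, where the constant is fixed by $\int_0^1g\,\dd y=1$. A second integration gives
\begin{equation}\label{eq_Riccati}
 -f'=r f(1-f).
\end{equation}
The solutions are Moebius transformations of $e^{rx}$. The condition $\int_0^1f\,\dd x=y$ selects the one with $f(0)=(1-e^{-ry})/(1-e^{-r})$. Hence the first letter has a truncated exponential law.

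This computation only motivates what follows. Let $\kappa(u)$ be the relative entropy, with respect to Lebesgue measure, of the probability density on $[0,1]$ proportional to $e^{-ut}$. We define
\begin{equation}\label{eq_kappa}
 \kappa(u)=\ln\frac{u}{1-e^{-u}}+\frac{u}{e^u-1}-1,\qquad K(r)=\int_0^1\kappa(rx)\,\dd x.
\end{equation}
The function $u\kappa'(u)=1-(u/2)^2/\sinh^2(u/2)$ increases from $0$ to $1$. We use the following consequences:
\begin{itemize}
\item $\kappa$ and $K$ are increasing, $\kappa(u)\sim u^2/24$ and $K(r)\sim r^2/72$ near $0$, and $\kappa(u)\le\ln(1+u)$.
\item For $\lambda>1$ we have $\kappa(\lambda u)\le\kappa(u)+\ln\lambda$, and $K(\lambda r)-K(r)$ is positive and increasing in $r>0$.
\end{itemize}

The function $K$ controls the boundaries of balls.

\begin{lemma}\label{Lemma_balls}
Take $0\le k\le N$ and $0<\delta<1$, and define $b$ by $(1+\delta)b=I_k/|B_k|$. Then
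$$
 \ln\frac{n!}{|B_k|}\ge nK(nb)-n\kappa(b)-2\delta^{-2}.
$$
\end{lemma}
\begin{proof}
Let $\sigma$ be Mallows with $q=e^{-b}$. Let $G$ be independent of $\sigma$, with $\mathrm{Prob}(G=j)=(1-q)q^j$ for $j\ge0$. Then $Y=\inv(\sigma)+G$ satisfies
$$
 \mathrm{Prob}(Y=j)=(1-q)|B_j|q^j/Z\le b.
$$
By log-concavity, $|B_{k-i}|\le|B_k|e^{-(1+\delta)bi}$ for $i\ge 0$. Hence $\mathrm{Prob}(Y=k-i)\le be^{-\delta bi}$, and $\E(k-Y)_+\le1/(\delta^2b)$. Since $\E G\le1/b$, we get $bk\le b\,\E\,\inv(\sigma)+2\delta^{-2}$. Therefore
$$
 \ln|B_k|\le\ln Z+bk\le H+2\delta^{-2},
$$
where $H=\ln Z+b\,\E\,\inv(\sigma)$ is the entropy of $\sigma$.

By \eqref{eq_product}, $\ln n!-H$ is the sum over $1\le m\le n$ of the relative entropies of geometric laws on $\{0,\dots,m-1\}$ with respect to the uniform ones. Under the density proportional to $e^{-bt}$ on $[0,m]$, the integer and fractional parts of $t$ are independent. So the $m$th term equals $\kappa(mb)-\kappa(b)$. The sum is at least $nK(nb)-n\kappa(b)$.
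\end{proof}

\subsection{Between boundaries and limit shapes}\label{Section_flux}

Our inductions run over $m\le n$, so we now work in $\Sym_m$. Given a set of letters $S\subset\{1,\dots,m\}$, put
$$
 \eta_x=\one_{\sigma(x)\in S},\qquad \chi_x=\eta_x(1-\eta_{x+1}).
$$
The next observation is the discrete source of \eqref{eq_Riccati}.

\begin{proposition}[Flux inequality]\label{Proposition_flux}
For every $A\subset\Sym_m$, every $S$, and every $1\le x<m$,
$$
 \sum_{\sigma\in A}(\eta_x-\eta_{x+1})\le\sum_{\sigma\in\partial A}\chi_x.
$$
\end{proposition}
\begin{proof}
The map $\sigma\mapsto\sigma s_x$ sends the elements of $A\setminus\partial A$ with $(\eta_x,\eta_{x+1})=(1,0)$ injectively to elements of $A$ with $(\eta_x,\eta_{x+1})=(0,1)$.
\end{proof}

The \emph{section} $A^a=\{\sigma\in A\mid\sigma(1)=a\}$ becomes a subset of $\Sym_{m-1}$ after we erase the first letter and relabel the others. Its boundary in $\Sym_{m-1}$ is contained in $\partial A$, so
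\begin{equation}\label{eq_sections}
 \sum_{a=1}^m|\partial A^a|\le|\partial A|.
\end{equation}
We write $\alpha=|A|/m!$, $\beta=|\partial A|/m!$ and $\alpha_a=|A^a|/(m-1)!$. Unless it has a subscript, $\E$ now refers to the uniform measure on $\Sym_m$. We have
$$
 \eta_1-\frac{|S|}m=\sum_{x=1}^{m-1}\Bigl(1-\frac xm\Bigr)(\eta_x-\eta_{x+1}).
$$
Thus Proposition \ref{Proposition_flux} implies
\begin{equation}\label{eq_Lorenz}
 \frac1m\sum_{a\in S}(\alpha_a-\alpha)\le\E[\one_{\partial A}W_S],\qquad W_S=\sum_{x=1}^{m-1}\Bigl(1-\frac xm\Bigr)\chi_x,\qquad \E W_S=\frac{|S|(m-|S|)}{2m}.
\end{equation}
If $S$ or its complement is a single letter, then $W_S\le1$. Hence
\begin{equation}\label{eq_sup}
 |\alpha_a-\alpha|\le m\beta.
\end{equation}

We also use Maurey's inequality \cite{Mau}, in the form given by Azuma's inequality. If a function $F$ on $\Sym_m$ changes by at most $c$ when any two letters are exchanged, then
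\begin{equation}\label{eq_Maurey}
 \mathrm{Prob}(F-\E F\ge t)\le\exp\left(-\frac{t^2}{2c^2m}\right),\qquad t\ge0.
\end{equation}

\section{Asymptotic theorems}

Here is our answer to Question \ref{Question_main}.

\begin{theorem}\label{Theorem_main}
For every $\eps>0$ there exists $C$ with the following property. If $A\subset\Sym_n$ satisfies $C^n\le|A|\le n!-C^n$ and $|B_k|\le|A|\le|B_{k+1}|$, then
$$
 |\partial A|\ge(1-\eps)|\partial B_k|.
$$
\end{theorem}

We derive it from two explicit inequalities, proved in Sections \ref{Section_large} and \ref{Section_small}.

\begin{theorem}[Large sets]\label{Theorem_large}
For every $\eps\in(0,1)$ there exists $c>0$ such that, for all large $n$, every $A\subset\Sym_n$ of density $\alpha=|A|/n!$ satisfies
$$
 \frac{|\partial A|}{n!}\ge\frac{6-\eps}{n^{3/2}}\bigl(\U(\alpha)-e^{-cn}\bigr).
$$
\end{theorem}

\begin{theorem}[Small sets]\label{Theorem_small}
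For every $\eps>0$ there exists $b_0>0$ such that, for all large $n$, every non-empty $A\subset\Sym_n$ with $b=|\partial A|/|A|\le b_0$ satisfies
$$
 \ln\frac{n!}{|A|}\le nK(nb)+\eps n.
$$
\end{theorem}

\begin{remark}
In particular, if $r>0$ is fixed and $|A|=n!\,e^{-nK(r)+o(n)}$, then $|\partial A|\ge(r-o(1))|A|/n$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{Theorem_main}]
Suppose that for some $\eps\in(0,1)$ there is a sequence of counterexamples with $C\to\infty$. By \eqref{eq_ball_bound}, both $k/n$ and $(N-k)/n$ tend to infinity, so Lemma \ref{Lemma_Mahonian}(1) applies.

We may assume $k\le N/2$. Otherwise, consider $A'=(\Sym_n\setminus A)\cup\partial A$. It satisfies $\partial A'\subset\partial A$ and $|B_{N-k-2}|\le|A'|\le|B_{N-k}|$. Since $I_{N-k-2}\sim I_{N-k-1}\sim I_k$, it is a counterexample with $\eps/2$ in place of $\eps$.

Put $D=\ln(n!/|B_k|)$, so that $\ln(n!/|A|)=D+o(1)$. Take $\delta=\eps/2$, and define $b\to0$ as in Lemma \ref{Lemma_balls}. Then
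\begin{equation}\label{eq_contrary}
 \frac{|\partial A|}{|A|}\le\lambda b,\qquad\text{where }\lambda=(1-\eps)(1+\delta)<1.
\end{equation}
After passing to a subsequence, we are in one of three cases.

\smallskip
{\bf Case 1: $D$ is bounded.} We may assume that $6n^{-3/2}(k-N/2)$ has a finite limit $x$. Then $\U(\alpha)\to\Phi'(x)$. Theorem \ref{Theorem_large} and Lemma \ref{Lemma_Mahonian}(2) give $|\partial A|\ge(1-o(1))I_k$, a contradiction.

\smallskip
{\bf Case 2: $D\to\infty$ and $D/n\to0$.} Lemma \ref{Lemma_balls} gives $K(nb)\to0$, so $nb\to0$. The same lemma then gives $n^3b^2/72\le(1+o(1))D$. By Theorem \ref{Theorem_large},
$$
 \frac{|\partial A|}{|A|}\ge(6-o(1))n^{-3/2}\sqrt{2D}\ge(1-o(1))b,
$$
which contradicts \eqref{eq_contrary}.

\smallskip
{\bf Case 3: $D/n$ is bounded away from $0$.} Lemma \ref{Lemma_balls}, Theorem \ref{Theorem_small} and \eqref{eq_contrary} give
$$
 K(nb)-o(1)\le D/n\le K(\lambda nb)+o(1).
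$$
The second inequality keeps $nb$ bounded away from $0$. Then $K(nb)-K(\lambda nb)$ is also bounded away from $0$, a contradiction.
\end{proof}

\section{Large sets}\label{Section_large}

We keep the notation of Section \ref{Section_flux}. The induction compares two quantities: the variance of the sections,
$$
 V=\frac1m\sum_{a=1}^m(\alpha_a-\alpha)^2,
$$
and the loss in the profile,
$$
 \Lambda=\U(\alpha)-\frac1m\sum_{a=1}^m\U(\alpha_a).
$$
We postpone the proofs of the two estimates that we need. In both, $0<\delta<1/2$.

\begin{lemma}\label{Lemma_variance}
We have $V\le m^2\beta^2$. If $\beta\ge2\delta^{-1}e^{-\delta^2m/128}$, then $V\le(\frac1{12}+4\delta)m^2\beta^2$.
\end{lemma}

\begin{lemma}\label{Lemma_Taylor}
For $0<\alpha<1$ we have $\Lambda\le V/\U(\alpha)$. If $|\alpha_a-\alpha|\le\delta\min(\alpha,1-\alpha)$ for all $a$, then $\Lambda\le V/\bigl(2(1-\delta)\U(\alpha)\bigr)$.
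\end{lemma}

\begin{proof}[Proof of Theorem \ref{Theorem_large}]
We prove inequalities of the form
\begin{equation}\label{eq_induction}
 \sqrt{v_m}\,\beta\ge\U(\alpha)-\omega\qquad\text{for all }A\subset\Sym_m,
\end{equation}
where $v_m$ is increasing in $m$ and $\omega\ge0$ is fixed.

Suppose that \eqref{eq_induction} holds for $m-1$ and fails for some $A\subset\Sym_m$. We apply it to the sections and use \eqref{eq_sections}, obtaining $\sqrt{v_{m-1}}\,\beta\ge\U(\alpha)-\Lambda-\omega$. Since $\sqrt{v_m}\,\beta<\U(\alpha)-\omega$, it follows that
\begin{equation}\label{eq_loss}
 \Lambda>\bigl(\sqrt{v_m}-\sqrt{v_{m-1}}\bigr)\beta\ge\frac{(v_m-v_{m-1})\beta}{2\sqrt{v_m}}\ge\frac{(v_m-v_{m-1})\beta^2}{2\,\U(\alpha)}.
\end{equation}

{\bf Step 1.} Take $\omega=0$ and $v_m=\sum_{j\le m}2j^2$. The case $m=1$ is trivial. The first parts of Lemmas \ref{Lemma_variance} and \ref{Lemma_Taylor} give $\Lambda\le m^2\beta^2/\U(\alpha)$, which rules out \eqref{eq_loss}. Hence, for all $m$ and all $A\subset\Sym_m$,
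\begin{equation}\label{eq_crude}
 \sqrt{2m^3}\,\beta\ge\U(\alpha).
\end{equation}

{\bf Step 2.} Fix a small $\delta>0$, a constant $c>0$ that is small enough in terms of $\delta$, and a large $n$. Put $\omega=e^{-cn}$ and $m_0=\lceil\delta n\rceil$, and define
$$
 v_{m_0}=2m_0^3,\qquad v_m=v_{m-1}+\frac{\frac1{12}+4\delta}{1-\delta}\,m^2\quad\text{for }m_0<m\le n.
$$
Note that $v_m\ge m^3/36$. By \eqref{eq_crude}, the inequality \eqref{eq_induction} holds for $m=m_0$. Suppose that it first fails for some $A\subset\Sym_m$ with $m\le n$. Then $\U(\alpha)>e^{-cn}$. We check that the second parts of both lemmas apply.

First, \eqref{eq_crude} gives $\beta\ge e^{-cn}/\sqrt{2n^3}$. If $c<\delta^3/128$ and $n$ is large, this exceeds $2\delta^{-1}e^{-\delta^2m/128}$.

Second, put $\bar\alpha=\min(\alpha,1-\alpha)$. There is an absolute constant $C_1$ such that $\U(\alpha)\le C_1\bar\alpha\sqrt{\ln(1/\bar\alpha)}\le C_1\sqrt{\bar\alpha}$. Hence $\ln(1/\bar\alpha)\le3cn$ for large $n$. By \eqref{eq_sup} and the failure of \eqref{eq_induction},
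$$
 |\alpha_a-\alpha|\le m\beta\le\frac{6\,\U(\alpha)}{\sqrt m}\le6C_1\sqrt{3c/\delta}\;\bar\alpha\le\delta\bar\alpha,
$$
provided that $c$ is small enough.

The two lemmas now give $\Lambda\le(v_m-v_{m-1})\beta^2/(2\,\U(\alpha))$, contradicting \eqref{eq_loss}. Thus \eqref{eq_induction} holds for $m=n$. It remains to note that $v_n=(\frac1{36}+O(\delta))n^3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lemma_variance}]
The first bound follows from \eqref{eq_sup}. For the second, note that an exchange of two letters changes $W_S$ by at most $4$. By \eqref{eq_Maurey}, $W_S$ exceeds $\E W_S+\delta m/2$ with probability at most $e^{-\delta^2m/128}\le\delta\beta/2$. Since $W_S\le m$, we get
$$
 \E[\one_{\partial A}W_S]\le\frac{m\beta}2\bigl(p(1-p)+2\delta\bigr),\qquad p=\frac{|S|}m.
$$
Let $d_1\ge\dots\ge d_m$ be the numbers $\alpha_a-\alpha$ in decreasing order. They sum to zero. We sum by parts, apply \eqref{eq_Lorenz} to the letters of the $j$ largest ones, and sum by parts again:
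\begin{align*}
 V&=\sum_{j=1}^{m-1}(d_j-d_{j+1})\,\frac{d_1+\dots+d_j}m
 \le\frac{m\beta}2\sum_{j=1}^{m-1}(d_j-d_{j+1})\Bigl(\frac jm\Bigl(1-\frac jm\Bigr)+2\delta\Bigr)\\
 &=\frac{m\beta}2\cdot\frac1m\sum_{j=1}^md_j\Bigl(1-\frac{2j-1}m\Bigr)+\delta m\beta(d_1-d_m)
 \le m\beta\sqrt{V/12}+2\delta m^2\beta^2.
\end{align*}
The last step uses the Cauchy--Schwarz inequality and \eqref{eq_sup}. So $z=\sqrt V/(m\beta)$ satisfies $z^2\le z/\sqrt{12}+2\delta$. This implies $z\le1/\sqrt{12}+2\sqrt{12}\,\delta$, and then $z^2\le\frac1{12}+4\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lemma_Taylor}]
Since $\U''=-1/\U$, for $0\le z\le\alpha$ we have
$$
 \U(\alpha)+\U'(\alpha)(z-\alpha)-\U(z)=\int_z^\alpha\frac{y-z}{\U(y)}\,\dd y.
$$
By concavity, $\U(y)\ge\U(\alpha)y/\alpha$. Also $(y-z)/y\le(\alpha-z)/\alpha$, so the integral is at most $(z-\alpha)^2/\U(\alpha)$. If $\alpha-z\le\delta\alpha$, then $\U(y)\ge(1-\delta)\U(\alpha)$, and the integral is at most $(z-\alpha)^2/\bigl(2(1-\delta)\U(\alpha)\bigr)$. The case $z\ge\alpha$ is symmetric. Now put $z=\alpha_a$ and average over $a$.
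\end{proof}

\section{Small sets and the Liouville equation}\label{Section_small}

In Section \ref{Section_large} the boundary was large enough for \eqref{eq_Maurey} to describe its typical elements. For small sets this fails. Instead, we compare the boundary with the set itself.

\subsection{Tight sets}

For a non-empty $A\subset\Sym_m$, put $b(A)=|\partial A|/|A|$, and let $\nu$ be the uniform probability measure on $A$.

\begin{definition}
The set $A$ is \emph{tight} if $b(A')\ge b(A)$ for all non-empty $A'\subset A$.
\end{definition}

Every non-empty $A$ contains a tight set $A'$ with $b(A')\le b(A)$, namely a subset that minimizes $b$. For a function $\xi$ on $\Sym_m$, put $|\nabla\xi|(\sigma)=\max_x|\xi(\sigma s_x)-\xi(\sigma)|$.

\begin{lemma}\label{Lemma_tight}
If $A$ is tight and $b=b(A)$, then every $\xi:\Sym_m\to\mathbb R$ satisfies
$$
 \E_\nu[\one_{\partial A}\,\xi]\le b\,\E_\nu\xi+\E_\nu|\nabla\xi|.
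$$
\end{lemma}
\begin{proof}
Let $E_t=\{\sigma\in A\mid\xi(\sigma)<t\}$. An element of $\partial E_t$ either lies in $\partial A\cap E_t$, or satisfies $\xi<t\le\xi+|\nabla\xi|$. We integrate the inequality $|\partial E_t|\ge b|E_t|$ over $t<M=\max\xi$, and get
$$
 \E_\nu[\one_{\partial A}(M-\xi)]+\E_\nu|\nabla\xi|\ge b\,\E_\nu(M-\xi).
$$
The terms with $M$ cancel, because $\nu(\partial A)=b$.
\end{proof}

\subsection{Subsolutions}

Fix a set of letters $S$, and let $f(x)=\nu(\sigma(x)\in S)$. Proposition \ref{Proposition_flux}, applied to $S$ and to its complement, gives
\begin{equation}\label{eq_f_Lipschitz}
 |f(x)-f(x+1)|\le b(A).
\end{equation}
For tight sets, this improves to a one-sided version of \eqref{eq_Riccati}.

\begin{lemma}\label{Lemma_subsolution}
Fix $T>0$. Let $A\subset\Sym_m$ be tight, with $b=b(A)>0$, and let $1\le x_1<x_2\le m$ satisfy $b(x_2-x_1)\le T$. Then
$$
 f(x_1)-f(x_2)\le b\sum_{x=x_1}^{x_2-1}f(x)(1-f(x))+o(1)\qquad\text{as }b\to0,
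$$
uniformly in $m$, $A$, $S$, $x_1$ and $x_2$.
\end{lemma}
\begin{proof}
Put $L=\lceil b^{-1/3}\rceil$. If $x_2-x_1\le L$, the claim follows from \eqref{eq_f_Lipschitz}. Otherwise, for $x_1\le x\le x_2-L$ define
$$
 y_x=\frac1{L+1}\sum_{i=0}^L\eta_{x+i},\qquad z_x=\frac1L\sum_{i=0}^{L-1}\chi_{x+i},
$$
and put
$$
 X=\sum_{x=x_1}^{x_2-1}\chi_x,\qquad Y=\sum_{x=x_1}^{x_2-L}y_x(1-y_x).
$$
Both $X$ and $Y$ lie in $[0,T/b]$, and $|\nabla X|\le4$. An adjacent exchange alters at most two of the $y_x$, so $|\nabla Y|\le2/L$. By Proposition \ref{Proposition_flux},
\begin{equation}\label{eq_flux_X}
 f(x_1)-f(x_2)\le\E_\nu[\one_{\partial A}X].
\end{equation}

{\bf Step 1.} We show that $X$ is close to $Y$ under $\nu$. The image of $\nu$ under $\sigma\mapsto\sigma s_j$ is within total variation distance $b$ of $\nu$. Hence, permuting the positions $x,\dots,x+L$ in any fixed way changes $\nu$ by at most $L^2b$.

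If these positions are permuted uniformly at random, then $y_x$ does not change, and $z_x$ has mean $\frac{L+1}Ly_x(1-y_x)$. By \eqref{eq_Maurey}, its standard deviation is $O(L^{-1/2})$. Therefore
$$
 \E_\nu|z_x-y_x(1-y_x)|\le L^2b+O(L^{-1/2})=o(1).
$$
Since $|X-\sum_xz_x|\le2L$, we conclude that $\E_\nu|X-Y|=o(1/b)$.

{\bf Step 2.} We transfer this estimate to the boundary. For $\xi=(X-Y)^2$ we have $b\xi\le T|X-Y|$ and $|\nabla\xi|\le12|X-Y|+36$. So Lemma \ref{Lemma_tight} gives $\E_\nu[\one_{\partial A}\xi]=o(1/b)$. By the Cauchy--Schwarz inequality and $\nu(\partial A)=b$,
$$
 \E_\nu\bigl[\one_{\partial A}|X-Y|\bigr]=o(1).
$$
Applying Lemma \ref{Lemma_tight} once more, now to $Y$, we get
$$
 \E_\nu[\one_{\partial A}X]\le b\,\E_\nu Y+2/L+o(1).
$$
Finally, the function $y(1-y)$ is concave, and $|\E_\nu y_x-f(x)|\le Lb$ by \eqref{eq_f_Lipschitz}. Hence
$$
 b\,\E_\nu Y\le b\sum_{x=x_1}^{x_2-1}f(x)(1-f(x))+TLb.
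$$
Together with \eqref{eq_flux_X}, this proves the lemma.
\end{proof}

\subsection{Comparison with the Moebius solution}

We next show that the first letter in a tight set is no more predictable than that of a Mallows permutation.

\begin{proposition}\label{Proposition_first_letter}
For every $\eps>0$ there exists $b_1>0$ with the following property. If $A\subset\Sym_m$ is tight and $b=b(A)\le b_1$, then the probabilities $p_a=|A^a|/|A|$ satisfy
$$
 \sum_{a=1}^mp_a\ln(mp_a)\le\kappa(mb)+\eps.
$$
\end{proposition}
\begin{proof}
Put $u=mb$. By \eqref{eq_sup}, $mp_a\le1+u$, so the claim holds when $u\le\eps$. It therefore suffices to consider a sequence of tight sets with $b\to0$ and $u\to u_*\in[\eps,\infty]$, and to prove the inequality along it with $o(1)$ in place of $\eps$.

{\bf Step 1.} We claim that for any sets of letters $S$ with $b|S|\to\tau<\infty$,
\begin{equation}\label{eq_first_letter}
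 \limsup\,\nu(\sigma(1)\in S)\le\frac{1-e^{-\tau}}{1-e^{-u_*}}.
\end{equation}
Take a subsequence along which the upper limit is attained. The functions $t\mapsto f(\lceil t/b\rceil)$ on $(0,u]$ have integral $b|S|$. By \eqref{eq_f_Lipschitz} and the Arzel\`a--Ascoli theorem, a further subsequence converges locally uniformly to a $1$-Lipschitz function $F:[0,u_*)\to[0,1]$. The value $F_0=F(0)$ is the left-hand side of \eqref{eq_first_letter}, and $\int_0^{u_*}F\le\tau$ by Fatou's lemma.

By Lemma \ref{Lemma_subsolution}, $-F'\le F(1-F)$ almost everywhere. By Gronwall's inequality, $F$ stays above the solution of the corresponding equation with the same initial value:
$$
 F(t)\ge\frac{F_0e^{-t}}{1-F_0+F_0e^{-t}}.
$$
Integrating, we get $\tau\ge-\ln\bigl(1-F_0(1-e^{-u_*})\bigr)$, which is \eqref{eq_first_letter}.

{\bf Step 2.} Let $p_{(1)}\ge\dots\ge p_{(m)}$ be the probabilities in decreasing order. Consider two non-increasing probability densities on $(0,u]$:
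$$
 \varphi(t)=\frac{p_{(\lceil t/b\rceil)}}b,\qquad\psi(t)=\frac{e^{-t}}{1-e^{-u}}.
$$
Both are bounded by a constant depending only on $\eps$, and
$$
 \sum_ap_a\ln(mp_a)-\kappa(u)=\int\varphi\ln\varphi-\int\psi\ln\psi.
$$
Put $\Delta(\tau)=\int_0^\tau(\varphi-\psi)$. Applying \eqref{eq_first_letter} to the most likely letters, we get $\sup_{\tau\le T}\Delta(\tau)\le o(1)$ for each fixed $T$. We also have $\Delta(\tau)\le\int_\tau^u\psi\le e^{-\tau}$ and $\Delta(0)=\Delta(u)=0$.

Fix $\delta>0$, and put $\theta=\ln(\varphi+\delta\psi)$. This function is non-increasing and bounded above, and $\theta(t)\ge\ln\delta-t$. Hence the positive measure $-\dd\theta$ has mass at most $C_2+\tau$ on $(0,\tau]$, where $C_2=C_2(\eps,\delta)$. Integration by parts gives, for every integer $T\ge1$,
$$
 \int(\varphi-\psi)\theta=\int\Delta\,(-\dd\theta)\le o(1)\,(C_2+T)+\sum_{j\ge T}e^{-j}(C_2+j+1).
$$
So the left-hand side is at most $o(1)$. By Jensen's inequality, $\int\psi(\theta-\ln\psi)\le\ln(1+\delta)$. Therefore
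$$
 \int\varphi\ln\varphi\le\int\varphi\theta\le\int\psi\theta+o(1)\le\int\psi\ln\psi+\delta+o(1).
$$
Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem_small}]
We may assume $b>0$, since otherwise $A=\Sym_n$. Take $b_1$ from Proposition \ref{Proposition_first_letter}, and put $b_0=b_1/(1+\eps)$.

We construct random tight sets $A_m\subset\Sym_m$ for $m=n,n-1,\dots,1$. First, $A_n$ is a tight subset of $A$ with $b(A_n)\le b$. Given $A_m$, we choose a letter $a$ with probability $p_a=|A_m^a|/|A_m|$. We let $A_{m-1}$ be a tight subset of the section $A_m^a$ with $b(A_{m-1})\le b(A_m^a)$, and we record $\zeta_m=\ln(mp_a)$.

Since $|A_{m-1}|\le p_a|A_m|$ and $|A_1|=1$, every outcome satisfies
\begin{equation}\label{eq_chain}
 \ln\frac{n!}{|A|}\le\sum_{m=2}^n\zeta_m.
\end{equation}
By \eqref{eq_sections}, the sequence $b(A_n),b(A_{n-1}),\dots$ is a non-negative supermartingale. By the maximal inequality, with probability at least $\eps/(1+\eps)$ we have
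\begin{equation}\label{eq_event1}
 b(A_m)\le(1+\eps)b\qquad\text{for all }m.
\end{equation}

Given the preceding choices, $\zeta_m$ has mean $h_m=\sum_ap_a\ln(mp_a)$ and second moment at most $(\ln m)^2+1$. Chebyshev's inequality shows that
\begin{equation}\label{eq_event2}
 \sum_{m=2}^n(\zeta_m-h_m)\le\eps n
\end{equation}
with probability at least $1-((\ln n)^2+1)/(\eps^2n)$.

Hence, for large $n$, some outcome satisfies both \eqref{eq_event1} and \eqref{eq_event2}. For this outcome, Proposition \ref{Proposition_first_letter} gives
$$
 h_m\le\kappa((1+\eps)mb)+\eps\le\kappa(mb)+2\eps.
$$
Now \eqref{eq_chain} yields
$$
 \ln\frac{n!}{|A|}\le\sum_{m=2}^n\kappa(mb)+3\eps n\le nK(nb)+\ln(1+n)+3\eps n.
$$
It remains to replace $\eps$ by $\eps/4$.
\end{proof}

\section{Further consequences}

\subsection{Neighborhoods}

Let $A^{+t}$ be the set of permutations within distance $t$ of $A$. Define the \emph{radius} $\rho(A)\in[0,N]$ of a non-empty set as the point at which the piecewise-linear interpolation of $k\mapsto|B_k|$ takes the value $|A|$. For balls, $\rho(B_k^{+t})=\rho(B_k)+t$ as long as $k+t\le N$.

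\begin{corollary}
For every $\eps>0$ there exists $C$ such that, if $t\ge1$ is an integer, $|A|\ge C^n$ and $|A^{+t}|\le n!-C^n$, then
$$
 \rho(A^{+t})\ge\rho(A)+(1-\eps)t.
$$
\end{corollary}
\begin{proof}
It suffices to treat $t=1$. Put $k=\lfloor\rho(A^{+1})\rfloor$. The set $A^{+1}\setminus A$ contains $\partial(A^{+1})$, so by Theorem \ref{Theorem_main} it has at least $(1-\eps/2)I_k$ elements. Suppose that the radius grows by less than $1$. Then, between the two radii, the interpolation has slope at most $\max(I_k,I_{k+1})$. By \eqref{eq_ball_bound} and Lemma \ref{Lemma_Mahonian}(1), this slope is at most $(1+\eps/2)I_k$ when $C$ is large, and the claim follows.
\end{proof}

\subsection{Bisection and bandwidth}

The \emph{bandwidth} of a graph is the smallest $w$ for which its vertices can be listed so that the ends of each edge are at most $w$ places apart.

\begin{corollary}
The minimum of $|\partial A|$ over sets with $|A|=n!/2$, and the bandwidth of the permutahedron, are both asymptotic to $\frac6{\sqrt{2\pi}}\,n!\,n^{-3/2}$.
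\end{corollary}
\begin{proof}
Theorem \ref{Theorem_large} bounds the first quantity from below, since $\U(1/2)=1/\sqrt{2\pi}$. Given a listing of bandwidth $w$, the boundary of its first half lies in the last $w$ places of that half. So it remains to bound the bandwidth from above.

Put $j(\sigma)=n-\sigma^{-1}(n)\in\{0,\dots,n-1\}$, and list the permutations in the lexicographic order of the pairs $(\inv(\sigma),j(\sigma))$. Erasing the letter $n$ identifies the class $(k,j)$ with the permutations of $n-1$ letters having $k-j$ inversions. By Lemma \ref{Lemma_Mahonian}, each class has at most $(\frac6{\sqrt{2\pi}}+o(1))(n-1)!\,n^{-3/2}$ elements. An edge joins a class $(k,j)$ to $(k+1,j)$ or to $(k+1,j+1)$, so it spans at most $n+2$ consecutive classes.
\end{proof}

\subsection{Lipschitz functions}

The computation behind \eqref{eq_Lorenz} also gives a statement without error terms.

\begin{proposition}
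Let $F:\Sym_n\to\mathbb R$ change by at most $1$ along each edge. Then for every convex function $\Psi:\mathbb R\to\mathbb R$,
$$
 \E\,\Psi(F-\E F)\le\E\,\Psi(\inv-N/2).
$$
In particular, the variance of $F$ is at most $n(n-1)(2n+5)/72$, with equality for $F=\inv$.
\end{proposition}
\begin{proof}
Put $F_a=\E[F\mid\sigma(1)=a]$. For every set of letters $S$,
$$
 \E[F\,(\eta_x-\eta_{x+1})]=\E[(F(\sigma)-F(\sigma s_x))\chi_x]\le\E\chi_x.
$$
Summing with the weights $1-x/n$, as in \eqref{eq_Lorenz}, gives
$$
 \sum_{a\in S}(F_a-\E F)\le|S|(n-|S|)/2.
$$
In words, the numbers $F_a-\E F$ are majorized by the numbers $j-(n+1)/2$, $1\le j\le n$.

Let $J$ be the centered number of inversions of a uniform element of $\Sym_{n-1}$. The restriction of $F$ to each section again changes by at most $1$ along edges. By induction on $n$, and then by Karamata's inequality for the convex function $t\mapsto\E\,\Psi(J+t)$,
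$$
 \E\,\Psi(F-\E F)\le\frac1n\sum_{a=1}^n\E\,\Psi(J+F_a-\E F)\le\frac1n\sum_{j=1}^n\E\,\Psi\Bigl(J+j-\frac{n+1}2\Bigr).
$$
By \eqref{eq_product}, the right-hand side equals $\E\,\Psi(\inv-N/2)$.
\end{proof}

\end{document}
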